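\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
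\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Independence of patching variables]{Independence of patching variables for the cohomology of unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Banach representations of $p$-adic $\GL_n$ obtained by patching the cohomology of a compact unitary Shimura variety do not depend on the patching variables. We assume that the residual Galois representation has large image and that the tame level has multiplicity one. There is no condition on the $p$-adic fields, the local Galois representations or the field of coefficients. The proof differentiates the Eichler--Shimura relation to obtain a connection on the patched module, and uses Rankin--Selberg estimates to show that this connection converges on the whole open unit polydisc. We apply this to definite unitary groups of odd rank.
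\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a CM field containing an imaginary quadratic field $F_0$, with maximal totally real subfield $F^+\neq\Q$. Let $W$ be a hermitian space over $F$ of dimension $n\geq2$, of signature $(1,n-1)$ at one real place and $(0,n)$ at the others, and let $\bG=\mathrm U(W)$. Fix a prime $p$ which splits in $F_0$, so that
\[G:=\bG(F^+\otimes\Q_p)\simeq\prod_{v|p}\GL_n(F_v^+).\]
Let $K^p$ be the stabilizer, away from $p$, of a lattice in $W$. Let $S$ be the set of places of $F^+$ above $2$, $p$, the primes ramified in $F$, and the primes at which the lattice is not self-dual. A \emph{level} is a compact open subgroup $U\subset G$ such that $K^pU$ is neat. It defines a smooth projective Shimura variety $X_U$ over $F$, of dimension $d=n-1$.

Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. Let $\m$ be a maximal ideal of the unramified Hecke algebra which occurs in the cohomology of some $X_U$ and is attached to a representation $\bar\rho:\Gamma_F\to\GL_n(k)$ of the absolute Galois group. We assume throughout:
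\begin{enumerate}
\item[(H1)] $p>\max(n,5)$, $\zeta_p\notin F$, and $\SL_n(k')\subset\bar\rho(\Gamma_F)\subset k^\times\GL_n(k')$ for a subfield $k'\subset k$.
\item[(H2)] Every nonzero Hecke eigenspace in $\varinjlim_UH^d(X_{U,\bar F},\cO)_\m\otimes\bar\Q_p$ has length $n$ as a representation of $G$.
\end{enumerate}

Fayad--Nekov\'a\v r \cite{FN} and Lee \cite{Lee} use Eichler--Shimura relations to determine the Galois action on the cohomology of Shimura varieties without passing to semisimplifications. Here their method gives
\[H^d(X_{U,\bar F},\cO)_\m\simeq\rho^{\mathrm{univ}}\otimes_RM_U,\]
where $R$ is the polarized deformation ring of $\bar\rho$, unramified outside $S$. What remains is to describe the second factor. As $U$ varies it carries an action of $G$, and one expects it to be governed by a $p$-adic local Langlands correspondence.

Caraiani, Emerton, Gee, Geraghty, Pa\v sk\=unas and Shin \cite{CEG} constructed a candidate for that correspondence by Taylor--Wiles--Kisin patching. Applied to the $M_U$, their construction gives a compact module $M_\infty$ with commuting actions of $G$ and
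\[R_\infty=R^{\loc}[[x_1,\dots,x_g]],\qquad R^{\loc}=\widehat{\bigotimes}_{v\in S}R_v^\square,\]
where $R^\square_v$ is the universal lifting ring at $v$. A \emph{point} is an $\cO$-algebra map $x:R_\infty\to\cO'$ to the ring of integers of a finite extension. It gives an admissible unitary Banach representation
\[\Pi(x)=\Hom^{\mathrm{cont}}_{\cO'}(M_\infty\otimes_{R_\infty,x}\cO',\cO')[1/p]\]
of $G$. When $x$ comes from a point of $R$, the representation $\Pi(x)^{\oplus n}$ is a Hecke eigenspace in completed cohomology. The patching variables $x_i$ have no local meaning, and \cite[\S1.1]{CEG} leaves open whether $\Pi(x)$ depends on them. Our main theorem is that it does not.

\begin{theorem}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}. Let $x$ and $x'$ be $\cO'$-valued points of $R_\infty$, or of two rings $R_\infty$ formed with different choices of Taylor--Wiles primes. If $x$ and $x'$ agree on $R^{\loc}$, then $\Pi(x)\simeq\Pi(x')$ as Banach representations of $G$.
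\end{theorem}

For $\GL_2(\Q_p)$ such a result follows by comparison with the known local correspondence \cite{CEG2}. For other groups, locality has been proved for particular parts of these representations, such as lattices in tame types \cite{EGS}, diagrams \cite{DL}, and companion constituents of finite slope \cite{BHS}. Theorem \ref{thm:main} concerns the whole representation at every point, whether or not that point is de Rham or trianguline.

\begin{remark}
Hypothesis (H2) is the usual condition of minimal level. By the multiplicity formula \cite[Theorem 1.7.1]{KMSW}, it holds if $K^p$ is a product of special maximal compact subgroups. (For the results assumed in \cite{KMSW}, see \cite{AGIKMS,HD}.) It is used only in \S\ref{sec:finite}.
\end{remark}

The construction in \cite{CEG} was made for definite unitary groups. When $n$ is odd, $\bG$ has an inner form $\bG'$ which is compact at infinity and has the same finite adelic points.

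\begin{theorem}\label{thm:definite}
Assume \textup{(H1)} and \textup{(H2)}, and let $n$ be odd. The conclusion of Theorem \ref{thm:main} holds for the module $M'_\infty$ obtained by patching automorphic forms of tame level $K^p$ on $\bG'$.
\end{theorem}

Both results come from parallel transport for a connection on $M_\infty$.

\begin{theorem}\label{thm:connection}
For each $i$ there is a continuous operator $\nabla_i$ on $M_\infty$, commuting with $G$, such that
\[\nabla_i(fa)=f\,\nabla_i(a)+\frac{\partial f}{\partial x_i}\,a\qquad(f\in R_\infty,\ a\in M_\infty).\]
It can be chosen so that, for some integer $m$, the operator $\nabla_i^l/l!$ on $M_\infty[1/p]$ has norm at most $l^{m-1}$ for all $l\geq1$.
\end{theorem}

To construct $\nabla_i$ we use the Chern class of the Hodge line bundle. It commutes with a Hecke operator $T_v$ on the generic fiber. On the integral model at $v$ it does not, and the failure is the Frobenius term of the Eichler--Shimura relation. This gives a class in the cohomology of the adjoint Galois representation with known residues, and global reciprocity turns that class into a Leibniz rule. On modular curves such classes were constructed from modular units by Flach \cite{Fl}. Their relation to derivations of the Hecke algebra is due to Mazur; see \cite{Wes}, and also \cite{DP}.

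An integral connection converges a priori only on discs of radius $p^{-1/(p-1)}$, so a second idea is needed. Self-duality and multiplicity one make the connection converge after the classical eigenforms of level $p^r$ have been separated from one another. (Self-duality was used to determine patched modules of finite level by Manning \cite{Man}.) The denominators needed to separate the eigenforms divide the discriminant of a Hecke algebra, which is an integer. We bound its archimedean size using Rankin--Selberg $L$-functions, as in the large sieve of Duke--Kowalski \cite{DK}. We then pass to infinite level with a version of the Dwork--Robba estimates \cite{DR} over a noncommutative Iwasawa algebra.

We do \emph{not} prove that $\Pi(x)$ is independent of the global data $(F,W,K^p,\bar\rho)$, or of the local deformations at the places of $S$ away from $p$. The isomorphisms we construct are not shown to preserve unit balls.

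\section{Derivatives of Eichler--Shimura Relations}

Let $\mathcal P$ be the set of primes of $F$ of degree one over $\Q$ which are not above $S$. If $v\in\mathcal P$ lies over $q$, then $q$ splits in $F_0$ and $\bG(F_v^+)=\GL_n(\Q_q)$. Frobenius elements are geometric, and $\epsilon$ is the cyclotomic character. We use the deformation theory of \cite[\S2]{CHT}, with the polarization $\rho^c\simeq\rho^\vee\epsilon^{1-n}$.

A \emph{Taylor--Wiles set} of depth $N\geq1$ is a nonempty finite set $Q\subset\mathcal P$, containing no conjugate pair, with two properties. First, each $w\in Q$ has norm $\equiv1\bmod p^N$, and $\bar\rho(\Frob_w)$ has distinct eigenvalues, which we order. Second, the map
\[H^1(\Gamma_{F^+,S},\ad\bar\rho(1))\longrightarrow\bigoplus_{w\in Q}H^1(\Gamma_{F_w},\ad\bar\rho(1))\]
is injective. Under (H1), the Chebotarev argument of \cite[Proposition 2.5.9]{CHT} gives such sets of fixed cardinality and arbitrary depth.

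Let $X_{Q,U}$ be obtained from $X_U$ by imposing the principal congruence level $K(w)$ at each $w\in Q$. The dominant diagonal matrices in $\GL_n(\Q_q)$ define commuting Hecke operators at this level. The ordering of the eigenvalues picks out an unramified character of the diagonal torus whose induction has the Hecke eigenvalues given by $\m$. Let $\n_w$ be the corresponding maximal ideal. We write $\m_Q$ for the ideal generated by the $\n_w$ and by $\m$ away from $Q$.

Let $(R_Q,\rho_Q)$ be the universal polarized deformation unramified outside $S\cup Q$. We will see in Proposition \ref{prop:coh} that
\[V_{Q,U}:=H^d(X_{Q,U,\bar F},\cO)_{\m_Q}=\rho_Q\otimes_{R_Q}M_{Q,U}.\]
By a \emph{transition operator} we mean the pullback or trace along a finite \'etale map $X_{Q,U'}\to X_{Q,U}$ given by an element of $G$. This section proves the following.

\begin{theorem}\label{thm:first}
Let $A$ be a finite $R_Q$-module and $D:R_Q\to A$ a continuous $\cO$-linear derivation. Suppose that the cocycle $y=D(\rho_Q)\rho_Q^{-1}$ of $\Gamma_F$ is a coboundary at every prime above $S$. Given finitely many levels $U$ and finitely many transition operators between them, there are $\cO$-linear maps
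\[\nabla:M_{Q,U}\to M_{Q,U}\otimes_{R_Q}A\]
which commute with these operators and satisfy $\nabla(fa)=f\nabla(a)+a\otimes Df$ for $f\in R_Q$.
\end{theorem}

\subsection{Integral models}
Let $\mathbb G\subset\bG(\A^\infty_{F^+})$ be the open subgroup of elements which lie in $K^p$ at each place whose residue characteristic does not split in $F_0$. We collect the standard geometric facts that we need.

\begin{proposition}\label{prop:models}
There is a $\mathbb G$-equivariant line bundle $\omega$ on the tower of Shimura varieties with the following properties.
\begin{enumerate}
\item Let $v$ be a prime of $F$ not above $S$. The tower with maximal level at $v$ extends to a tower of smooth projective schemes $\sX$ over $\cO_{F_v}$, with finite \'etale transition maps. The bundle $\omega$ and the action of $\mathbb G$ away from $v$ extend.
\item Let $v\in\mathcal P$ lie over $q$. Then $\omega$ is ample, and is the cotangent space of a one-dimensional $q$-divisible group $\sG$ of height $n$ on $\sX$. Deeper levels at $v$ have models given by Drinfeld level structures on $\sG$.
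\item Let $T_{v,i}=p_{1*}p_2^*$ be the correspondence classifying subgroups $C\subset\sG[q]$ of order $q^i$, where $p_2$ divides by $C$. Then $\Frob_v$, acting on cohomology, is a root of
\[\sum_{i=0}^n(-1)^iq^{i(i-1)/2}T_{v,i}X^{n-i}.\]
The transpose of $T_v:=T_{v,1}$ is $T_{v^c}$.
\item Let $\sY$ be the integral model of $T_v$. Both $p_j:\sY\to\sX$ are finite flat. The map $\varphi:p_2^*\omega\to p_1^*\omega$ induced by $\sG\to\sG/C$ vanishes exactly on the Cartier divisor $Y_0$ where $C$ is the kernel of Frobenius. The map $p_1$ identifies $Y_0$ with the special fiber $\sX_s$, and then $p_2|_{Y_0}$ is the Frobenius.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the moduli space of pairs $(A_0,A)$ from \cite[\S3]{RSZ}, with CM type induced from $F_0$. It is the product of our Shimura variety with a torsor under a finite class group. Its integral models are constructed in \cite[\S4]{RSZ}. At primes split in $F_0$ they have the description of \cite[III.4]{HT}, which includes the Hecke action at the other places of the same residue characteristic. Put $\omega=\Hom(H^1_{\mathrm{dR}}(A_0),\omega_A)$, on the distinguished eigenspace of $F$ where $\omega_A$ has rank one, and put $\sG=\Hom(A_0[v^\infty],A[v^\infty])$. The class group acts by tensoring $A_0$ and $A$ with the same ideal, so all these objects descend to the quotient.

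Part (3) is the congruence relation \cite{Wed}. For the structure of $\sY$ see \cite[\S3]{TY}. On $Y_0$, the Frobenius of the pair $(A_0,A)$ is $p_2$ followed by an element of the class group, which gives (4).
\end{proof}

Galois representations are normalized so that the polynomial in (3) is the characteristic polynomial of $\Frob_v$.

\subsection{The ordinary locus}
Let $w$ or $w^c$ belong to $Q$, with residue characteristic $q$. Put $X=X_{Q,U}$ and $\Lambda=\cO/\varpi^j$. Let $X^{\ord}$ be the locus of ordinary reduction in the adic space of $X_{F_w}$. Part (1) of the next lemma is a form of results of Boyer \cite{Boy} and Caraiani--Scholze \cite{CS}.

\begin{lemma}\label{lem:ord}
\begin{enumerate}
\item The restriction $R\Gamma(X_{\bar F_w},\Lambda)\to R\Gamma(X^{\ord}_{\bar F_w},\Lambda)$ becomes an isomorphism after localizing at $\n_w$.
\item On the tower of the $X^{\ord}$, the class $c_1(\omega)$ vanishes in cohomology equivariant for $\mathbb G$ away from $w$.
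\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may take coefficients $\bar k$. Call a smooth representation of $\GL_h(\Q_q)$, or of its subgroup $\GL_h^0$ of elements with unit determinant, \emph{regular} if its Jacquet module has nonzero localization at a character $\mathrm{diag}(t_i)\mapsto\prod\alpha_i^{v_q(t_i)}$ with distinct $\alpha_i$. As $q\equiv1\bmod p$, the principal series attached to such a character is irreducible and spherical.

Let $Z$ be the non-ordinary locus in the special fiber of the Drinfeld tower. The fiber of the restriction map is dual to $R\Gamma(Z,R\Psi\bar k)^{K(w)}$, up to shift and twist. By Jacquet's lemma it suffices to show that no $H^i(Z,R\Psi\bar k)$ is regular.

Stratify $Z$ by the height $h\geq2$ of the connected part of $\sG$. By \cite[IV.2]{HT}, the compactly supported cohomology of a stratum is parabolically induced from that of a subscheme on which $\GL_h^0$ acts trivially. The stalks of the nearby cycles there are the cohomology groups of the Lubin--Tate tower of height $h$. Jacquet modules and localization commute with cohomology and with stalks. By the geometric lemma, it is therefore enough to show that the cohomology of the Lubin--Tate tower, taken modulo $q^\Z$, is not regular.

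Decompose this cohomology under the Bernstein center \cite{Helm}. Suppose a principal series as above occurs, and take the lowest degree in which it does. It is the only simple object with its supercuspidal support, so it occurs there as a subrepresentation. By the Hochschild--Serre spectral sequence, its spherical vector contributes to the cohomology at level $\GL_h(\Z_q)$. The space at this level is a union of discs, whose cohomology comes from characters of the determinant. These are not regular for $h\geq2$, a contradiction.

(2) At level $K(w)$ the canonical subgroup is a locally constant line in $\mathbb F_q^n$. Choosing once and for all a generator of each line gives a section $P$ of the formal group of $\sG$. If $t$ is a local coordinate on this formal group, then $dt/t(P)$ generates $\omega$. A change of coordinate multiplies this generator by a section of $1+\cO^{\circ\circ}_X$. Thus the equivariant class of $\omega$ comes from $H^1(1+\cO_X^{\circ\circ})$. Since $q\neq p$, that sheaf is uniquely $p$-divisible, and the Kummer class vanishes.
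\end{proof}

\subsection{Structure of the cohomology}
Conjugating the coordinates in an orthogonal basis of $W$ gives an automorphism of $\bG$. A hermitian lattice over a local field is isomorphic to its conjugate, as one checks on orthogonal summands of rank at most two. After composing with an adelic inner automorphism we thus obtain an automorphism $\theta$ which preserves $K^p$ and is $g\mapsto{}^tg^{-1}$ at $p$ and on $\mathcal P$. It induces antiholomorphic isomorphisms $X_{Q,U}(\C)\simeq X_{Q,\theta U}(\C)$.

Let $\Delta_Q$ be the product over $w\in Q$ of the $p$-Sylow subgroups of the diagonal tori of $\GL_n(\mathbb F_q)$.

\begin{proposition}\label{prop:coh}
Let $Q$ be a Taylor--Wiles set, or empty.
\begin{enumerate}
\item The cohomology of $X_{Q,U}$ localized at $\m_Q$ is concentrated in degree $d$. The module $V_{Q,U}$ is free over $\cO[\Delta_Q]$, and for $Q'\subset Q$ its $\Delta_{Q'}$-coinvariants are $V_{Q\smallsetminus Q',U}$.
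\item The ring $R_Q$ acts on $V_{Q,U}$, and $V_{Q,U}=\rho_Q\otimes_{R_Q}M_{Q,U}$, compatibly with transition operators.
\item There are $R_Q$-linear isomorphisms $M_{Q,U}\simeq\Hom_{\cO[\Delta_Q]}(M_{Q,\theta U},\cO[\Delta_Q])$ under which pullbacks are adjoint to traces.
\end{enumerate}
\end{proposition}

\begin{proof}
Twist Poincar\'e duality by the antiholomorphic isomorphism. The $T_{v,i}$ and the operators at $Q$ become self-adjoint, because their double cosets are stable under transposition.

(1) Suppose $Q\neq\emptyset$. The ordinary locus of the special fiber is affine, so Lemma \ref{lem:ord}(1) and Artin vanishing kill the $\n_w$-localized cohomology with coefficients $k$ in degrees above $d$. Duality kills it below $d$. The rest, including the case $Q=\emptyset$, is the usual comparison at Taylor--Wiles primes \cite[\S\S5--6]{KT}. That comparison is stated at Iwahori level, which gives the same localization by Jacquet's lemma.

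(2) By base change \cite{Lab}, a Hecke eigensystem $\lambda$ in characteristic zero comes from a conjugate self-dual automorphic representation $\pi_\lambda$ of $\GL_n(\A_F)$. It is cuspidal as $\bar\rho$ is irreducible. Its Galois representation $\rho_\lambda$ satisfies local-global compatibility \cite{Car}. Hence $R_Q$ acts, compatibly with $\Delta_Q$.

The Zariski closure of the image of $\rho_\lambda$ contains $\SL_n$, by (H1) and \cite{Mano}. By Proposition \ref{prop:models}(3), each $\gamma\in\Gamma_F$ satisfies the characteristic polynomial of $\rho_\lambda(\gamma)$ on the $\lambda$-eigenspace. The eigenspace is therefore semisimple by \cite[Theorem 1.7]{FN}, which is also recalled in \cite[\S3.1]{Lee}. An irreducible summand factors through the Zariski closure of the image of $\rho_\lambda$, and all its weights are weights of $\rho_\lambda$. So it is $\rho_\lambda$. Since $V_{Q,U}$ is torsion-free, $R_Q[\Gamma_F]$ acts through $\End(\rho_Q)$, and Morita equivalence gives (2).

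(3) The twisted pairing gives such isomorphisms for $V_{Q,U}\simeq M_{Q,U}^n$. For finitely many levels and operators, the Krull--Schmidt theorem then gives them for $M_{Q,U}$. The sets of these isomorphisms are compact, so we may pass to the limit.
\end{proof}

\subsection{The Flach class}\label{ss:flach}
Fix the data of Theorem \ref{thm:first}, and let $\Lambda=\cO/\varpi^j$ with $\varpi^jA=0$. Write $\rho=\rho_Q$, and let $V=\rho\otimes M$ be the sum of the $V_{Q,U}/\varpi^j$ over the given levels. Choose an open ideal $J\subset R_Q$ which kills $M$ and $A$ and is killed by $D$.

Choose a finite set $P\subset\mathcal P$ with distinct residue characteristics, different from those of $Q$, such that the elements $T_v=\tr\rho(\Frob_v)$, $v\in P$, generate $R_Q/J$. After localizing at the $\n_w$ the cohomology is torsion-free, so all its eigensystems have Galois representations. Since $p>n$, traces distinguish their reductions. We may therefore enlarge $P$ so that the $T_v$ isolate $\m_Q$ at the given levels, even when one $v$ is omitted.

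Put
\[\cA=\Lambda[T_v:v\in P]\otimes_\Lambda\Lambda\langle s_1,\dots,s_e\rangle.\]
The second factor is a free algebra, whose generators act as the given transition operators and the projections onto the given levels. The groups $\Ext^b_\cA(M,M)$ are finite. The two actions of $R_Q$ on them agree, because the $T_v$ are central in $\cA$. Hence, as $\Gamma_F$-modules,
\[\Ext^b_\cA(V,V)=\ad\rho\otimes_{R_Q}\Ext^b_\cA(M,M).\]
Put $\cE=\Ext^1_\cA(M,M)$.

Given a smooth $\mathbb G$-equivariant \'etale sheaf of $\Lambda$-modules on the tower, take its sections over $\bigsqcup_UX_{Q,U,\bar F}$ and localize at the ideal defined by the $T_v$ and the $\n_w$. This is a left exact functor $\Phi$ to $\cA$-modules with a discrete action of $\Gamma_F$, and $R\Phi(\Lambda)=V[-d]$. Applying it to the equivariant class $c_1(\omega):\Lambda\to\Lambda(1)[2]$ gives
\[\mathsf L\in\Ext^2_{\cA[\Gamma_F]}(V,V(1)).\]
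There is a spectral sequence
\[H^a(\Gamma_F,\Ext_\cA^b(V,V)(1))\Rightarrow\Ext^{a+b}_{\cA[\Gamma_F]}(V,V(1)).\]
By (H1) we have $H^0(\Gamma_F,\ad\bar\rho(1))=0$. So the image of $\mathsf L$ in $\Ext^2_\cA(V,V(1))$ is zero, and $\mathsf L$ determines a class
\[\mathsf c\in H^1(\Gamma_F,\ad\rho\otimes\cE(1)).\]

\subsection{Local behavior of the Flach class}
For $v\in P$ write $\cA=\cA'[T_v]$. If $\xi\in\End_{\cA'}(V)$, let $\delta_v(\xi)\in\Ext^1_\cA(V,V)$ be the class of $V\oplus V$, with $\cA'$ acting diagonally and $T_v$ acting by $\left(\begin{smallmatrix}T_v&\xi\\0&T_v\end{smallmatrix}\right)$. We use the same notation for $M$. At a prime where $\rho$ is unramified, the \emph{residue} of $\mathsf c$ is its restriction to inertia, viewed in $\ad\rho\otimes\cE$.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item The class $\mathsf c$ is locally trivial at $w$ and $w^c$, for $w\in Q$.
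\item It is unramified away from $S$, $Q$, $P$ and their conjugates.
\item For $v\in P$ over $q$, its residues at $v$ and $v^c$ are
\[\pm\rho(\Frob_v)\otimes\delta_v(1)\qquad\text{and}\qquad\mp q^d\rho(\Frob_{v^c})^{-1}\otimes\delta_v(1),\]
with a sign independent of $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Lemma \ref{lem:ord}(1), $V[-d]$ is a direct summand of the cohomology of the ordinary locus in the derived category of $\cA[\Gamma_{F_w}]$-modules, compatibly with $c_1(\omega)$. By Lemma \ref{lem:ord}(2), $\mathsf L$ restricts to zero.

(2) Let $I$ be the inertia group. Construct $\mathsf L$ on the smooth models over the strict henselization. This shows that $\mathsf L|_I$ is inflated from its image in $\Ext^2_\cA(V,V(1))$, which is zero.

(3) Work over the strict henselization at $v$, with inertia group $I$. Let $\pi:\sP\to\sX$ be the $\mathbb G_m$-torsor of $\omega$, and let $\int$ denote integration along its fibers. On the generic fiber we have a triangle of $\cA[I]$-modules
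\[V[-d]\longrightarrow R\Phi(R\pi_*\Lambda)\longrightarrow V(-1)[-d-1]\]
with boundary map $\pm\mathsf L$. Over $\cA'[I]$ it is inflated from the integral model, where it splits as in (2). Let $s$ be such a splitting. Then $T_vs-sT_v$ defines an element of
\[\Ext^1_{\cA'[I]}(V(-1),V)=\Ext^1_{\cA'}(V(-1),V)\oplus\End_{\cA'}(V).\]
The connecting map of the resolution $0\to\cA\otimes_{\cA'}V\to\cA\otimes_{\cA'}V\to V\to0$ sends this element to $\pm\mathsf L|_I$. If $\xi$ is its second component, the residue of $\mathsf c$ is therefore $\pm\delta_v(\xi)$.

We can read off $\xi$ on cohomology. Take $a\in H^{d+1}(\sP,\Lambda)$ and apply $T_v$ on the generic fiber. After localization, the residue of $T_va$ along $\sP_s$ is $\pm\pi^*\xi(\int a)$. Note that $\pi^*$ is injective and $\int$ is surjective in these degrees.

Now $T_va=p_{1*}a'$, where $a'$ is the class $p_2^*a$ transported from $p_2^*\sP$ to $p_1^*\sP$ by $\varphi$. This class is defined away from $Y_0$. Let $\mathscr N=\Hom(p_2^*\omega,p_1^*\omega)$, and consider
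\[p_1^*\sP\times_\sY\mathscr N^\times\to p_2^*\sP,\qquad(u,\nu)\mapsto\nu^{-1}u.\]
By base change for $\int$, the pullback of $p_2^*a$ has residue $-\pi^*p_2^*\int a$ along the zero section of $\mathscr N$. Pulling back by the section $\varphi$ shows that the boundary of $a'$, in cohomology with supports in $Y_0$, is $-\cl(Y_0)\cup\pi^*p_2^*\int a$. By Proposition \ref{prop:models}(4) and the projection formula, its trace is
\[-\cl(\sX_s)\cup\pi^*\Frob_v{\textstyle\int}a.\]
So $\xi=\pm\Frob_v$.

At $v^c$ the operator $T_v$ is the transpose of $T_{v^c}$. In the same calculation $\nu^{-1}u$ becomes $\nu u$, which changes the sign. The roles of $p_1$ and $p_2$ are exchanged, and $p_2|_{Y_0}$ has degree $q^d$. So $\xi=\mp q^d\Frob_{v^c}^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:first}}
The local invariants of $\tr(y\cup\mathsf c)\in H^2(\Gamma_F,A\otimes_{R_Q}\cE(1))$ add up to zero. They vanish above $S$ by the hypothesis on $y$. By Proposition \ref{prop:local}, only $v$ and $v^c$ for $v\in P$ can contribute. Up to a common sign, these two primes contribute
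\[\Big(\tr\big(y(\Frob_v)\rho(\Frob_v)\big)-q^d\tr\big(y(\Frob_{v^c})\rho(\Frob_{v^c})^{-1}\big)\Big)\otimes\delta_v(1).\]
The polarization gives $T_v=\tr\rho(\Frob_v)=q^d\tr\rho(\Frob_{v^c})^{-1}$, so this equals $2D(T_v)\otimes\delta_v(1)$. As $p$ is odd,
\[\sum_{v\in P}D(T_v)\otimes\delta_v(1)=0.\]
The image of this sum in $\Ext^1_\cA(M,M\otimes A)$ is the class of the extension in which the $s_i$ act diagonally and $T_v$ has off-diagonal entry $D(T_v)$. A splitting gives a map $\nabla$ which commutes with the $s_i$ and satisfies the Leibniz rule for each $T_v$. Since these generate $R_Q/J$, the rule holds for all of $R_Q$.\qed

\section{Patching}

\subsection{The patched module}
Choose a family of Taylor--Wiles sets of fixed cardinality, and an ultrafilter along which the depth tends to infinity. Let $R_Q^\square$ be the deformation ring framed at $S$, and put $M^\square_{Q,U}=M_{Q,U}\otimes_{R_Q}R_Q^\square$. Ultrafilter patching \cite[\S9]{Sch}, \cite[\S3]{GN} gives an $R^{\loc}$-algebra $R_\infty$ and finite $R_\infty$-modules $M_{\infty,U}$ with transition operators. Modulo any power of the maximal ideal, any finite part of this structure is isomorphic to the corresponding part of $(R_Q^\square,M^\square_{Q,U})$ for most $Q$, in the sense of the ultrafilter.

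The groups $\Delta_Q$ and the framing variables give a power series ring $S_\infty$ over $\cO$, with augmentation ideal $\fa$ and a map to $R_\infty$. By Proposition \ref{prop:coh}, $M_{\infty,U}$ is finite free over $S_\infty$, and
\[R_\infty/\fa=R,\qquad M_{\infty,U}/\fa=M_U,\qquad M_{\infty,U}\simeq\Hom_{S_\infty}(M_{\infty,\theta U},S_\infty).\]
We put $M_\infty=\varprojlim_UM_{\infty,U}$, using traces.

Let $K^0=\prod_{v|p}\GL_n(\cO_{F_v^+})$. Fix $r_0\geq1$ such that the principal congruence subgroup $K\subset K^0$ modulo $p^{r_0}$ is a level. It is a uniform pro-$p$ group, and $K_r=K^{p^r}$ is the principal congruence subgroup modulo $p^{r_0+r}$. As the cohomology lies in one degree, $M_\infty$ is finite free over $S_\infty[[K]]$, with $K_r$-coinvariants $M_r:=M_{\infty,K_r}$.

\begin{lemma}
The ring $R_\infty$ is a power series ring $R^{\loc}[[x_1,\dots,x_g]]$.
\end{lemma}

\begin{proof}
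We check formal smoothness. Let $A'\to A$ be a small extension of Artinian $R^{\loc}$-algebras. A map $R_\infty\to A$ comes from a framed deformation of type $Q$, where $Q$ has arbitrarily large depth $N$. At $w\in Q$ this deformation is a sum of characters, and these lift to $A'$ once $p^N$ kills $1+\m_{A'}$. At $S$ the lifts are given.

By Poitou--Tate duality and the definition of $Q$, the group $H^2(\Gamma_{F^+,S\cup Q},\ad\bar\rho)$ injects into the sum of the local groups, and $H^1(\Gamma_{F^+,S\cup Q},\ad\bar\rho)$ surjects onto the sum of the local groups at $S$. So a global lift exists, and it can be adjusted to agree with the given lifts at $S$.
\end{proof}

\subsection{The connection}\label{ss:conn}
Fix $i$ and put $\partial=\partial/\partial x_i$. A \emph{connection} on an $R_\infty$-module is an additive operator satisfying the Leibniz rule for $\partial$. We write $\partial^{[l]}=\partial^l/l!$, and similarly $\nabla^{[l]}$.

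\begin{proposition}\label{prop:conn}
The $M_{\infty,U}$ have connections which commute with all transition operators.
\end{proposition}

\begin{proof}
Fix $j$ and finitely many levels and operators. For most $Q$, $\partial$ induces a derivation $R_Q^\square\to R_\infty/\m_\infty^j$ which kills $R^{\loc}$. At a prime above $S$, $\rho_Q$ is conjugate to a representation with entries in $R^{\loc}$, so the associated cocycle is a coboundary there. Apply Theorem \ref{thm:first}, and extend to $M^\square_{Q,U}$ by the Leibniz rule. We obtain maps $M_{\infty,U}/\m_\infty^{j+1}\to M_{\infty,U}/\m_\infty^j$ which satisfy the Leibniz rule and commute with the given operators. The sets of such maps are finite and nonempty, so their inverse limit is nonempty.
\end{proof}

\begin{lemma}\label{lem:ann}
Let $N$ be a $p$-torsion-free $R_\infty$-module with a connection for every $i$. Then the image of $R_\infty$ in $\End(N)$ is $\cT_0[[x_1,\dots,x_g]]$, where $\cT_0$ is the image of $R^{\loc}$.
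\end{lemma}

\begin{proof}
The annihilator of $N$ is closed, $p$-saturated, and stable under $\partial$. It is thus stable under each $\partial^{[l]}$. With $f$ it contains $f|_{x_i=0}=\sum_l(-x_i)^l\partial^{[l]}f$, and hence all coefficients of $f$.
\end{proof}

Apply this to $M_0=M_{\infty,K}$, and choose $z_1,\dots,z_s\in R^{\loc}$ such that $(\varpi,z_1,\dots,z_s)$ is a system of parameters of $\cT_0$. Put
\[B_0=\cO[[z_1,\dots,z_s,x_1,\dots,x_g]],\qquad B=B_0[[K]].\]
Then $M_0$ is finite over $B_0$, of depth $\dim S_\infty=\dim B_0$. So it is free, say of rank $m$. Lifting a basis gives a surjection $B^m\to M_\infty$. Its kernel has no $K$-coinvariants, since $H_1(K,M_\infty)=0$. Therefore
\[M_\infty\simeq B^m.\]
Every $M_{\infty,U}$ is likewise finite free over $B_0$.

By local duality, the $S_\infty$-dual and the $B_0$-dual of $M_{\infty,U}$ are both the Pontryagin dual of its top local cohomology, naturally for $R_\infty$-linear maps. We obtain perfect pairings
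\[\beta:M_{\infty,U}\times M_{\infty,\theta U}\to B_0\]
for which $R_\infty$ is self-adjoint and pullbacks are adjoint to traces. Given connections $\nabla'$ as in Proposition \ref{prop:conn}, define $\nabla''$ by
\begin{equation}\label{eq:adjoint}
\beta(\nabla''a,b)+\beta(a,\nabla'b)=\partial\beta(a,b).
\end{equation}
The $\nabla''$ are again connections commuting with transition operators. From now on we use
\[\nabla=\tfrac12(\nabla'+\nabla'').\]
It induces a continuous $G$-equivariant connection on $M_\infty$.

\section{Congruences at Finite Level}\label{sec:finite}

In this section $C$ denotes a constant independent of $r\geq1$, which may change from line to line. We fix an isomorphism $\bar\Q_p\simeq\C$. Valuations and lengths are normalized so that $p$ has valuation one.

\subsection{Principal series types}
The last congruence subgroup of $\Gamma_r=K^0/K_r$ is $\prod_{v|p}\mathrm M_n(k_v)$, where $k_v$ is the residue field at $v$. It lies in $K/K_r$, and its characters are indexed by tuples of matrices. Let $\varepsilon_r\in\Q[K/K_r]$ be the idempotent of those characters for which each matrix has $n$ distinct eigenvalues in $k_v$. It is central in $\Q[\Gamma_r]$. Since $p>n$, its rank on $\Q[K/K_r]$ is $c_0|K/K_r|$, with $c_0>0$ independent of $r$.

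The irreducible representations of $\Gamma_r$ on which $\varepsilon_r=1$ are induced from characters of the Borel subgroup whose components at each $v$ have ratios of maximal conductor \cite{Hill}. They all have the same dimension $D_r$, and they are types for principal series blocks \cite{Roche}. Consequently, if an irreducible smooth representation of $G$ contains one of them, its space of $K_r$-invariants is exactly that type.

Let $\cF_r$ be the set of eigensystems $\lambda:R\to\bar\Q_p$ occurring in $\varepsilon_r(M_{K_r}\otimes\bar\Q_p)$. By (H2), each eigenspace is an irreducible representation of $\Gamma_r$ of dimension $D_r$.

\subsection{A bound for discriminants}

\begin{proposition}\label{prop:disc}
Let $\nu=\#\cF_r$. There are $t_1,\dots,t_\nu\in R$ such that
\[v\big(\det(\lambda(t_j))_{\lambda\in\cF_r,\,j}\big)\leq Cr\,|K/K_r|/D_r.\]
\end{proposition}

\begin{proof}
Let $\cF$ be the set of $\mathrm{Aut}(\C)$-conjugates of the cuspidal representations $\pi_\lambda$, $\lambda\in\cF_r$, in the sense of \cite{Clo}. They are conjugate self-dual and have a fixed infinitesimal character. Each has an eigenspace of dimension at least $D_r$ in $H^d(X_{K_r}(\C),\C)$. Lifting a triangulation of $X_K(\C)$ gives
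\[\#\cF\leq C|K/K_r|/D_r.\]
These representations are tempered \cite{Car}, and their conductors are at most $p^{Cr}$. At $p$ this is clear from the type. Away from $p$ it holds because the Swan conductor of $\rho_\lambda$ equals that of $\bar\rho$.

Let $\mathbf a=(a_v)$ run over the families of partitions with at most $n$ parts, indexed by the primes of $F$ outside $S$ and almost all empty. Put $\|\mathbf a\|=\prod_vNv^{|a_v|}$. Let $s_{\mathbf a}(\pi)$ be the product of the Schur polynomials $s_{a_v}$ evaluated at the unitary Satake parameters of $\pi$. By Cauchy's identity,
\[L^S(s,\pi\times\pi'^\vee)=\sum_{\mathbf a}s_{\mathbf a}(\pi)\overline{s_{\mathbf a}(\pi')}\,\|\mathbf a\|^{-s}.\]
Fix a smooth function $\phi\geq0$, compactly supported in $(0,2)$ and equal to $1$ on $[1/2,1]$. Consider the Gram matrix
\[g_{\pi,\pi'}=\sum_{\mathbf a}s_{\mathbf a}(\pi)\overline{s_{\mathbf a}(\pi')}\,\phi(\|\mathbf a\|/Y),\qquad\pi,\pi'\in\cF.\]
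If every $a_v$ has $n$ equal parts, then $|s_{\mathbf a}(\pi)|=1$. Hence $g_{\pi,\pi}\gg Y^{1/n}$ for large $Y$.

For $\pi\neq\pi'$ the $L$-function is entire, and its conductor is at most $p^{Cr}$ by \cite{BH}. Apply Mellin inversion, move the contour to $\mathrm{Re}(s)=1/(2n)$, and use the convexity bound. This gives $|g_{\pi,\pi'}|\leq p^{Cr}Y^{1/(2n)}$. So the Gram matrix is diagonally dominant, and hence invertible, for some $Y\leq p^{Cr}$.

It follows that the matrix $(s_{\mathbf a}(\pi))$, with $\|\mathbf a\|\leq2Y$, has rank $\#\cF$. Multiply its columns by $\|\mathbf a\|^{d/2}$. The entries become products of Schur polynomials in eigenvalues of Frobenius on $H^d(X_{K_r})$. They are algebraic integers of absolute value at most $p^{Cr}$, and $\mathrm{Aut}(\C)$ permutes the rows. The square of a nonzero maximal minor is therefore a rational integer of absolute value at most $p^{Cr\#\cF}$. So that minor has valuation at most $Cr\#\cF$.

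By Laplace expansion, the same bound holds for some maximal minor of the rows indexed by $\cF_r$. On these rows, each column consists of the values of an element of $R$.
\end{proof}

\subsection{A stable lattice}
Let $\cO_r$ be the ring of integers of a finite extension over which all representations of $\Gamma_r$ are defined. Let $\cD_r$ be the discrete valuation ring obtained by localizing $B_0\otimes\cO_r$ at the uniformizer of $\cO_r$. Put
\[M_r^\varepsilon=(M_r\otimes_{B_0}\cD_r)\cap\varepsilon_r(M_r\otimes_{B_0}\cD_r)[1/p].\]

\begin{proposition}\label{prop:lattice}
There is a $\cD_r$-lattice in $M_r^\varepsilon[1/p]$ which is stable under all $\nabla^{[l]}$ and contains $M_r^\varepsilon$ with colength at most $Cr|K/K_r|$.
\end{proposition}

\begin{proof}
Extend scalars to $\cO_r$ throughout. Choose a stable lattice $\sigma^\circ$ in each irreducible representation $\sigma$ of $\Gamma_r$ on which $\varepsilon_r=1$. Put
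\[N_\sigma=\Hom_{\Gamma_r}(\sigma^\circ,M_r),\qquad N=\bigoplus_\sigma N_\sigma,\]
and let $\cT$ be the image of $R_\infty$ in $\End(N)$. The module $N[1/p]$ is projective over $S_\infty[1/p]$. Its geometric fiber at $\fa$ is a sum of eigenlines, one for each $\lambda\in\cF_r$.

Lift the $t_j$ of Proposition \ref{prop:disc} to $R_\infty$, and let $\Delta=\det(\tr(t_it_j\mid N))\in S_\infty$. Modulo $\fa$ this is $\det(\lambda(t_j))^2\neq0$. So the generic fiber $\cK$ of $\cT$ is \'etale of degree $\nu$, and $N$ is generically free of rank one over $\cK$. The Gauss valuation of $\Delta$ is at most the valuation of its constant term.

Let $\cT_\eta$ be the semilocalization of $\cT$ at the primes minimal over $p$. It is obtained by localizing either $S_\infty$ or $B_0$ at the uniformizer. Let $\widetilde\cT$ be its normalization. The length of $\widetilde\cT/\cT_\eta$ over the localization of $S_\infty$ is at most half the Gauss valuation of $\Delta$.

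Since $K/K_r$ is a $p$-group, $M_r/\varpi$ and $M_0/\varpi$ have the same support. So the residue fields of $\cT_\eta$ have degree at most $m$ over that of $\cD_r$. Hence
\[\mathrm{length}_{\cD_r}(\widetilde\cT/\cT_\eta)\leq Cr|K/K_r|/D_r.\]
The module $\widetilde N=\widetilde\cT N_\eta$ is free of rank one over $\widetilde\cT$. As $\cD_r$ has infinite residue field, $\widetilde N$ has a generator $e\in N_\eta$. Thus the same bound holds for the length of $\widetilde N/N_\eta$.

We claim that $\widetilde N$ is stable under the $\nabla^{[l]}$. Work on one field factor of $\cK$. There $M_r^\varepsilon[1/p]$ is $\sigma\otimes\cK e$ for a single $\sigma$. The pairing $\beta$ is the trace of a $\cK$-bilinear pairing. By Schur's lemma that pairing is a constant form on $\sigma$ multiplied by some $u\in\cK^\times$. Write $\nabla'e=a'e$ and $\nabla''e=a''e$. Then \eqref{eq:adjoint} gives $a'+a''=\partial u/u$. So $\nabla e=(\partial u/2u)e$, and
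\[\sum_lT^l\nabla^{[l]}e=\Big(u^{-1}\sum_lT^l\partial^{[l]}u\Big)^{1/2}e.\]

By Lemma \ref{lem:ann}, $\cT=\cT_0[[x_1,\dots,x_g]]$. So $\widetilde\cT$ is a localization of the power series ring over the normalization of $\cT_0$. It is stable under the $\partial^{[l]}$, and its maximal ideals are generated by elements killed by $\partial$. In the last formula we may therefore replace $u$ by a unit of $\widetilde\cT$. The series in parentheses then lies in $1+T\widetilde\cT[[T]]$, and so does its square root, as $p$ is odd. This proves the claim.

Finally, Fourier inversion on $\Gamma_r$ gives
\[|\Gamma_r|M_r^\varepsilon\subset\bigoplus_\sigma\sigma^\circ\otimes N_{\sigma,\eta}\subset M_r^\varepsilon.\]
The lattice $|\Gamma_r|^{-1}\bigoplus_\sigma\sigma^\circ\otimes\widetilde\cT N_{\sigma,\eta}$ is stable and contains $M_r^\varepsilon$. The colength is at most
\[D_r\cdot\mathrm{length}(\widetilde N/N_\eta)+v(|\Gamma_r|)\,m\,|K/K_r|\leq Cr|K/K_r|.\qedhere\]
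\end{proof}

\section{Convergence Criterion}

\subsection{An abstract convergence criterion}
The next result involves no automorphic forms.

\begin{theorem}\label{thm:criterion}
Let $p$ be odd, let $K$ be a uniform pro-$p$ group, and put $K_r=K^{p^r}$. Let $B_0$ be a power series ring over $\cO$, with a partial derivative $\partial$. Let $M$ be a free module of rank $m$ over $B=B_0[[K]]$, with an operator $\nabla$ satisfying the Leibniz rule for $B$. Define $\cD_r$ as above, for any finite extensions $\cO_r$ of $\cO$.

Suppose there are $c_0,C>0$ such that, for each $r\geq1$:
\begin{enumerate}
\item there is a central idempotent $\varepsilon_r\in\Q[K/K_r]$ of rank at least $c_0|K/K_r|$;
\item the lattice $M_r^\varepsilon$ formed from the $K_r$-coinvariants of $M$ has colength at most $Cr|K/K_r|$ in a $\cD_r$-lattice stable under all $\nabla^{[l]}$.
\end{enumerate}
Then $\nabla^{[l]}$ has norm at most $l^{m-1}$ on $M[1/p]$, for all $l\geq1$.
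\end{theorem}

Let $g_1,\dots,g_h$ be an ordered basis of $K$, and put $b_j=g_j-1$. An element of $B[1/p]$ is a series $a=\sum a_\alpha b^\alpha$. For $0\leq t<1$ put
\[v_t(a)=\inf_\alpha\big(v(a_\alpha)+t|\alpha|\big),\]
where $v$ is the Gauss valuation on $B_0$. For $t>0$ the associated graded ring is a polynomial ring in the symbols of the $b_j$, so $v_t$ is multiplicative \cite[Theorem 4.5]{ST}. As $t\to0$, $v_t(a)$ decreases to $v_0(a)$.

The first lemma compares $v_t$ with the lattice valuation $v$ on $\cD_r[K/K_r][1/p]$. It refines the counting argument behind the rank estimates of Harris \cite{Har}. Put $\eta=c_0/(4h)$.

\begin{lemma}\label{lem:detect}
Let $0\neq a\in B[1/p]$ and $t=p^{-r}$. Suppose that $v_t(a)-v_{t/p}(a)\leq\eta$. Then $\varepsilon_r\cD_r[K/K_r][1/p]$ has a subspace of dimension at least $\frac12c_0|K/K_r|$ on which
\[v(fa)\leq v(f)+v_t(a)+h.\]
\end{lemma}

\begin{proof}
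If $b^\alpha$ occurs in the symbol of $a$ for $v_t$, then $v_{t/p}(a)\leq v_t(a)-t|\alpha|(1-1/p)$. Hence $|\alpha|\leq2\eta p^r$.

The $b^\gamma$ with all $\gamma_j<p^r$ form a basis of the group ring. The projection to the group ring replaces each power of $b_j$ by its remainder modulo $(1+b_j)^{p^r}-1$, a polynomial whose symbol is $b_j^{p^r}$. So the projection fixes the basis monomials and strictly increases $v_t$ on all other monomials.

Let $f$ be a combination of the $b^\gamma$ with all $\gamma_j<(1-2\eta)p^r$. The symbol of $fa$ involves only basis monomials, so the image of $fa$ in the group ring still has $v_t$ equal to $v_t(f)+v_t(a)$. On the group ring $v\leq v_t\leq v+h$, which gives the inequality. These $f$ form a subspace of codimension at most $2\eta h|K/K_r|=\frac12c_0|K/K_r|$. Intersect it with the image of $\varepsilon_r$.
\end{proof}

The second lemma is the estimate of Dwork and Robba \cite{DR}. We give the proof to show that commutativity is not needed.

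\begin{lemma}\label{lem:DR}
Let $\mathfrak D$ be a division algebra over $\Q_p$ with a multiplicative non-archimedean norm. Let $\mathsf d$ be a derivation with $|\mathsf d^{[l]}y|\leq\varrho^{-l}|y|$ for all $y$ and $l$. Given $y_1,\dots,y_m\in\mathfrak D$ and $l\geq1$, there are $e_0,\dots,e_{m-1}\in\mathfrak D$ such that
\[\mathsf d^{[l]}y_i=\sum_{j<m}e_j\,\mathsf d^jy_i\quad\text{for all }i,\qquad|e_j|\leq l^{m-1}\varrho^{j-l}.\]
\end{lemma}

\begin{proof}
We use induction on $m$. We may assume $y_1\neq0$, and write $y_i=y_1w_i$. For $l'\geq1$ we have $\mathsf d^{[l']}w_i=l'^{-1}\mathsf d^{[l'-1]}(\mathsf dw_i)$, and $\mathsf dw_1=0$. The inductive hypothesis for $\mathsf dw_2,\dots,\mathsf dw_m$, together with $|l'^{-1}|\leq l'$, gives the assertion for the $w_i$. Now expand $\mathsf d^{[l]}(y_1w_i)$, and then $\mathsf d^j(y_1^{-1}y_i)$, by the Leibniz rule. The factors $|y_1|$ and $|y_1|^{-1}$ cancel.
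\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\mathbf e$ be a basis of $M$, written as a column, and let $\nabla^{[l]}\mathbf e=U_l\mathbf e$. The matrix $l!\,U_l$ has entries in $B$. Taking $v_t$ of a matrix to be the minimum over its entries, put
\[\mu_t=\max\Big(0,\ \limsup_l\frac{-v_t(U_l)}{l}\Big)\leq\frac1{p-1}.\]

\emph{Step 1: there is $\kappa<1$ with $\mu_t\leq\kappa\mu_0$ for all $t=p^{-r}$, $r\geq1$.}

Let $a\neq0$ be an entry of some $U_l$, and put $w_r=v_{p^{-r}}(a)$. Let $L_r$ be the intersection of $\cD_r[K/K_r]$ with the image of $\varepsilon_r$, so that $M_r^\varepsilon=L_r^m\mathbf e$. The lattice $L_r$ is spanned by elements of $\cO[K/K_r]$, and these commute with $\nabla$. Hypothesis (2) therefore gives
\[\mathrm{length}\big((L_ra+L_r)/L_r\big)\leq Cr|K/K_r|.\]
If $w_r-w_{r+1}\leq\eta$, then Lemma \ref{lem:detect} shows that this length is at least $\frac12c_0|K/K_r|(-w_r-h)$. So there is $C_1>0$, independent of $a$ and $r$, such that
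\[w_r-w_{r+1}\leq\eta\quad\Longrightarrow\quad w_r\geq-C_1r.\]
Given $r$, the condition on the left holds for some $r'$ with $r\leq r'\leq r+(w_r-v_0(a))/\eta$. Then $w_r\geq w_{r'}\geq-C_1r'$. With $\kappa=C_1/(C_1+\eta)$, this rearranges to give
\[w_r\geq\kappa\,v_0(a)-C_1r.\]
Dividing by $l$ and letting $l\to\infty$ proves Step 1.

\emph{Step 2: for $t>0$ and $\mu>\mu_t$, we have $v_t(U_l)\geq-l\mu-(m-1)\log_pl$.}

Extend $v_t$ to $B[T]$ by giving $T$ valuation $\mu$, and put $\varrho=p^{-\mu}<1$. The ring $B[T]$ is a noetherian domain. Let $\mathfrak D$ be the completion of its division ring of fractions. The bound $|\mathsf d^{[l]}y|\leq\varrho^{-l}|y|$ for $\mathsf d=d/dT$ holds for polynomials. It extends to fractions by the Leibniz rule, and then to $\mathfrak D$.

For a matrix $U$ over $B[1/p]$, write $U^\sharp=\sum_j(\partial^{[j]}U)T^j$. This converges in $\mathfrak D$ and has the same norm as $U$. The series $Y=\sum_lU_lT^l$ also converges, and Taylor's formula gives
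\[\mathsf d^{[l]}Y=U_l^\sharp Y,\qquad\Big(\sum_lU_l^\sharp(-T)^l\Big)Y=1.\]
Apply Lemma \ref{lem:DR} to the entries of a row of $Y$, and cancel $Y$ on the right. The corresponding row of $U_l^\sharp$ is then a combination of rows of the integral matrices $j!\,U_j^\sharp$, $j<m$, with coefficients of norm at most $l^{m-1}\varrho^{-l}$. This proves Step 2.

The two steps give $v_t(U_l)\geq-l\kappa\mu_0-(m-1)\log_pl$ for all $t=p^{-r}$. The bound is uniform in $t$, so it holds for $t=0$. Hence $\mu_0\leq\kappa\mu_0$, and $\mu_0=0$. Thus $v_0(U_l)\geq-(m-1)\log_pl$, and the Leibniz rule gives the same bound for the operator $\nabla^{[l]}$.
\end{proof}

\subsection{Proof of Main Theorem}\label{ss:proof}
Theorem \ref{thm:connection} follows from \S\ref{ss:conn}, Proposition \ref{prop:lattice} and Theorem \ref{thm:criterion}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\tau$ lie in the maximal ideal of $\cO'$. By Theorem \ref{thm:connection}, the series
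\[\exp(\tau\nabla_i)=\sum_l\tau^l\nabla_i^{[l]}\]
converges in operator norm on $(M_\infty\otimes\cO')[1/p]$. It commutes with $G$, and its inverse is $\exp(-\tau\nabla_i)$. It is semilinear for the automorphism $x_i\mapsto x_i+\tau$ of $R_\infty\otimes\cO'$. After multiplication by a power of $p$, it and its inverse are continuous endomorphisms of $M_\infty\otimes\cO'$.

So it identifies $\Pi(x)$ with $\Pi(x')$ whenever $x$ and $x'$ differ only by $\tau$ in the coordinate $x_i$. Changing one coordinate at a time proves the theorem for a single ring $R_\infty$.

Now take two families of Taylor--Wiles sets, $(Q_a)$ and $(Q'_b)$. Patch the family $(Q_a\cup Q'_b)$ along the product ultrafilter. The two sets have disjoint residue characteristics for most $(a,b)$, because the depths tend to infinity. By Proposition \ref{prop:coh}(1), each of the original pairs $(R_\infty,M_\infty)$ is obtained from the new pair by taking coinvariants for the diamond operators of the other family. Thus $x$ and $x'$ define points of the new ring with the same Banach representations as before, and the first case applies.
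\end{proof}

\section{Application to definite unitary groups}

\subsection{Proof of Theorem \ref{thm:definite}}
Let $n$ be odd. Let $M'_{Q,U}$ be the localization at $\m_Q$ of the $\cO$-valued functions on the Shimura set of $\bG'$ with the level of $X_{Q,U}$. These are $R_Q$-modules, and patching them gives $M'_\infty$.

By (H1), $\Gamma_{F^+}\smallsetminus\Gamma_F$ contains an element whose square has distinct eigenvalues under $\bar\rho$. To see this, use that $g\,{}^tg^{-1}$ has distinct eigenvalues for suitable antidiagonal matrices $g$ of any given determinant. By Chebotarev, there is a prime $\mathfrak q\notin S$ of $F^+$, of degree one over $q$ and inert in $F$, such that $\bar\rho(\Frob_{\mathfrak q\cO_F})$ has distinct eigenvalues.

We use the following results of Xiao and Zhu \cite[Theorem 1.1.4, \S\S1.2--1.4]{XZ}, applied to the moduli space of \cite{RSZ}. The basic locus at $\mathfrak q$ has dimension $d/2$, and its components are indexed by the Shimura set of $\bG'$. The cycle class map and its transpose give maps
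\[M'_{Q,U}\xrightarrow{\ a\ }V_{Q,U}\xrightarrow{\ b\ }M'_{Q,U}\]
which commute with Hecke operators away from $q$. The composite is a spherical Hecke operator at $q$, independent of the level. Its Satake transform vanishes only where the Hecke polynomial at $\mathfrak q$ has a repeated root.

Thus $ba$ divides, in the rational Hecke algebra, a power of the discriminant of that polynomial. This discriminant acts invertibly on $M'_{Q,U}$ by the choice of $\mathfrak q$. After modifying $b$, we may assume that $ba$ is a nonzero integer independent of $Q$ and $U$.

The components are defined over $\mathbb F_{q^2}$, since Frobenius permutes them through the class group of Proposition \ref{prop:models}; see \cite{VW}. So $a$ lands in a single Frobenius eigenspace of $\rho_Q\otimes M_{Q,U}$, which is a copy of $M_{Q,U}$. After patching, $M'_\infty[1/p]$ is the image of an idempotent $e$ of $M_\infty[1/p]$ which commutes with $R_\infty$ and $G$.

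On $M_r^\varepsilon[1/p]$, the operator $e$ acts through an idempotent of the algebra $\cK$ in the proof of Proposition \ref{prop:lattice}. So it commutes with $\nabla_i$ there. The matrix entries of the $B$-linear map $[\nabla_i,e]$ therefore kill $\varepsilon_r\cD_r[K/K_r]$ for every $r$. A nonzero element of $B[1/p]$ satisfies the hypothesis of Lemma \ref{lem:detect} for large $r$, so these entries are zero. Hence $\exp(\tau\nabla_i)$ preserves $M'_\infty[1/p]$, and the argument of \S\ref{ss:proof} applies.\qed

\begin{thebibliography}{99}
\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.
\bibitem{Boy} P. Boyer, \emph{Sur la torsion dans la cohomologie des vari\'et\'es de Shimura de Kottwitz--Harris--Taylor}, J. Inst. Math. Jussieu 18 (2019).
\bibitem{BHS} C. Breuil, E. Hellmann, B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
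\bibitem{BH} C. Bushnell, G. Henniart, \emph{An upper bound on conductors for pairs}, J. Number Theory 65 (1997).
\bibitem{Car} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).
\bibitem{CEG} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas, S. W. Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
\bibitem{CEG2} \bysame, \emph{Patching and the $p$-adic Langlands program for $\GL_2(\Q_p)$}, Compos. Math. 154 (2018).
\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem{Clo} L. Clozel, \emph{Motifs et formes automorphes}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
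\bibitem{DP} H. Darmon, A. Pozzi, \emph{Flach classes and generalised Hecke eigenvalues}, in Springer Proc. Math. Stat. 527.
\bibitem{DL} A. Dotto, D. Le, \emph{Diagrams in the mod $p$ cohomology of Shimura curves}, Compos. Math. 157 (2021).
\bibitem{DK} W. Duke, E. Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).
\bibitem{DR} B. Dwork, P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).
\bibitem{EGS} M. Emerton, T. Gee, D. Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. 200 (2015).
\bibitem{FN} K. Fayad, J. Nekov\'a\v r, \emph{Semisimplicity of certain Galois representations occurring in \'etale cohomology of unitary Shimura varieties}, Amer. J. Math. 141 (2019).
\bibitem{Fl} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. 109 (1992).
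\bibitem{GN} T. Gee, J. Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem{Har} M. Harris, \emph{$p$-adic representations arising from descent on abelian varieties}, Compos. Math. 39 (1979); correction, ibid. 121 (2000).
\bibitem{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, 2001.
\bibitem{Helm} D. Helm, \emph{The Bernstein center of the category of smooth $W(k)[\GL_n(F)]$-modules}, Forum Math. Sigma 4 (2016).
\bibitem{Hill} G. Hill, \emph{Semisimple and cuspidal characters of $\GL_n(\cO)$}, Comm. Algebra 23 (1995).
\bibitem{KMSW} T. Kaletha, A. M\'inguez, S. W. Shin, P.-J. White, \emph{Endoscopic classification of representations: inner forms of unitary groups}, arXiv:1409.3731.
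\bibitem{KT} C. Khare, J. Thorne, \emph{Potential automorphy and the Leopoldt conjecture}, Amer. J. Math. 139 (2017).
\bibitem{Lab} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press, 2011.
\bibitem{Lee} S. Y. Lee, \emph{Semisimplicity of \'etale cohomology of certain Shimura varieties}, arXiv preprint, 2022.
\bibitem{Man} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).
\bibitem{Mano} J. Manoharmayum, \emph{A structure theorem for subgroups of $\GL_n$ over complete local Noetherian rings with large residual image}, Proc. Amer. Math. Soc. 143 (2015).
\bibitem{RSZ} M. Rapoport, B. Smithling, W. Zhang, \emph{Arithmetic diagonal cycles on unitary Shimura varieties}, Compos. Math. 156 (2020).
\bibitem{Roche} A. Roche, \emph{Types and Hecke algebras for principal series representations of split reductive $p$-adic groups}, Ann. Sci. \'ENS 31 (1998).
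\bibitem{ST} P. Schneider, J. Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem{Sch} P. Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem{TY} R. Taylor, T. Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
\bibitem{VW} I. Vollaard, T. Wedhorn, \emph{The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$ II}, Invent. Math. 184 (2011).
\bibitem{Wed} T. Wedhorn, \emph{Congruence relations on some Shimura varieties}, J. Reine Angew. Math. 524 (2000).
\bibitem{Wes} T. Weston, \emph{Algebraic cycles, modular forms and Euler systems}, J. Reine Angew. Math. 543 (2002).
\bibitem{XZ} L. Xiao, X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\end{thebibliography}

\end{document}
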